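\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{addB}{Addendum B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\hgt}{\operatorname{ht}}

\title{On torsion-free groups whose actions on compact manifolds are trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite, finitely presented, torsion-free group that has no non-trivial action by homeomorphisms on any compact manifold, nor on any Euclidean space. This answers a question of Fisher and Silberman. If the dimension of the manifold is bounded in advance, the group can be taken to be the fundamental group of a finite aspherical complex.
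\end{abstract}

\tableofcontents

\section{Introduction.}

A countable group acts faithfully on the line, preserving orientation, exactly when it has a left-invariant order. This criterion gives many torsion-free groups with no faithful action in dimension one. Among them are the torsion-free finite index subgroups of $\mathrm{SL}(3,\Z)$, by a theorem of Witte \cite{wi} that was extended to other higher rank lattices by Deroin and Hurtado \cite{dh}. Orders are no longer available in dimension two, since the group of homeomorphisms of the disc fixing the boundary is not left-orderable \cite{hy}.

In higher dimensions, the known ways to prevent a group from acting are of two kinds. The first is to ask the action to preserve some structure. Brown, Fisher and Hurtado \cite{bfh} treat differentiable actions of lattices in low dimensions, and Fisher and Silberman \cite{fs} give finitely presented torsion-free groups with no non-trivial smooth volume preserving action on any compact manifold (see also \cite{pt} for recent work on groups with property (T)). The second is to use torsion. By a theorem of Mann and Su \cite{ms}, a simple group containing $(\Z/p)^k$ for all $k$ can only act trivially on a compact manifold. Torsion is likewise the tool in \cite{bv}, \cite{abj} and \cite[Proposition 20]{gc}.

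This led Fisher and Silberman \cite[Section 4.2]{fs} to ask whether some finitely generated, or even finitely presented, torsion-free group has no non-trivial action on any compact manifold. They pose the question both for homeomorphisms and for diffeomorphisms. They also point out that, beyond the circle, no obstruction was known for any torsion-free group to act by homeomorphisms on any compact manifold. The closest result we know is due to Le Roux \cite{lr}, who found torsion-free groups with no \textit{free} orientation preserving action on the plane. We answer the question in its strongest form:
\begin{center}
\textit{There is an infinite, finitely presented, torsion-free group all of whose actions by homeomorphisms on compact manifolds are trivial.}
\end{center}

The following example shows where the obstruction comes from. Let a group $\Delta$ act on the plane by compactly supported homeomorphisms, preserving a pair of points, and let $w:\Delta\to\Z/2$ record which elements exchange the two points. Along a compactly supported isotopy, each element turns the pair by a whole number of half turns. Hence $w$ lifts to a homomorphism $\Delta\to\Z$, and so $w^2=0$ in $H^2(\Delta;\Z/2)$. Now, there are torsion-free groups with a homomorphism $w$ none of whose powers vanishes. We will see that such a group, once placed inside a suitable larger group, cannot exchange two points according to $w$ in a compact manifold of any dimension.

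\begin{definition}
An action of a group on a manifold $M$ is \textit{homologically trivial} if the induced action on $H_*(M;\Z/2)$ is trivial.
\end{definition}

For instance, any action by homeomorphisms homotopic to the identity is homologically trivial. Our main result needs no compactness.

\begin{thmA}
There exists an infinite, finitely presented, torsion-free group $G$ such that every homologically trivial action of $G$ by homeomorphisms on a manifold is trivial.
\end{thmA}

The group $G$ has infinite cohomological dimension, but this is needed only to treat all dimensions at once. Recall that a group is of \textit{type F} if it is the fundamental group of a finite aspherical complex.

\begin{addB}
For every $n\geq1$ there exists an infinite group of type F all of whose homologically trivial actions on manifolds of dimension at most $n$ are trivial.
\end{addB}

Call a manifold \textit{homologically finite} if $H_*(M;\Z/2)$ is finite. Compact manifolds and contractible manifolds are examples. From the two statements above we deduce the following.

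\begin{thmC}
\leavevmode
\begin{enumerate}
\item There is an infinite, finitely presented, torsion-free group with no non-trivial action by homeomorphisms on any homologically finite manifold.
\item There is a $2$-generated, torsion-free, infinite simple group with the same property.
\item For every $n\geq 1$ there is an infinite group of type F with no non-trivial action by homeomorphisms on any homologically finite manifold of dimension at most $n$.
\end{enumerate}
\end{thmC}

\begin{remark}
Some hypothesis on the homology is necessary, since every finitely generated group is the deck group of a covering of a closed surface. To our knowledge, Theorem C is new even for the single manifold $\R^2$.
\end{remark}

\begin{remark}
The scheme of the proof resembles that of D\'avalos \cite{da}, who produces an invariant `wall' for certain torus homeomorphisms. He has a periodic family of strips, each containing \textit{anchors}, that is, sets that cannot leave the strip. His Main Lemma passes the property of being tied to an anchor from one strip to the next, with a uniform constant, and it is then run around the family. Here the strips correspond to a cyclic family of subgroups, the anchors to fixed points, and his anchored arcs to pairs of points. We borrow some terminology from \cite{da}; its arguments are planar, while ours is a cohomological one, which works in every dimension.
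\end{remark}

\begin{remark}
Several ideas come from earlier work. The cycle of four groups is modelled on Higman's group \cite{h1}. That torsion-free groups can imitate the cohomology of finite groups goes back to Kan and Thurston \cite{kt}. Acyclic groups were used to kill characteristic classes of finite subgroups by Berrick \cite{be}. Our covering argument is of Borsuk--Ulam type, as in \cite{ya}, and half turns were used against the Klein bottle relation in \cite{lr}.
\end{remark}

Our method needs large centralizers, and it says nothing about hyperbolic or random groups. We also do not know whether the dependence on $n$ in item (3) can be removed:

\begin{question}
Is there an infinite group of type F with no non-trivial action by homeomorphisms on any compact manifold?
\end{question}

Section \ref{s.prel} collects the embedding theorems and the algebraic topology that we use. Theorem C is deduced from the other two statements in Section \ref{s.C}. The group $G$ is built in Section \ref{s.I}, and its actions are studied in Section \ref{s.II}. Section \ref{s.B} contains the proof of Addendum B.

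\section{Notations.}

A \textbf{manifold} is a Hausdorff, second countable topological manifold of some fixed dimension, possibly disconnected and possibly with boundary. Groups are discrete, and \textbf{actions} on spaces are by homeomorphisms. The set of points fixed by all elements of a group $H$ is denoted by $\Fix(H)$.

Homology and cohomology have coefficients in $\Z/2$ unless other coefficients are shown. A map is a \textbf{homology equivalence} if it induces an isomorphism in homology, and hence also in cohomology.

A group $K$ is \textbf{acyclic} if $H_q(K;\Z)=0$ for all $q>0$. An acyclic group is perfect, and $H_q(K;V)=0$ for $q>0$ and every trivial module $V$.

A \textbf{character} of a group $\Delta$ is a homomorphism $w:\Delta\to\Z/2$, which we regard as an element of $H^1(\Delta)$. Its \textbf{height} is
$$\hgt(w)=\sup\{m\geq 0 \,:\, w^m\neq0 \text{ in } H^m(\Delta)\}.$$

For a manifold $M$, we write $P(M)=\{(x,y)\in M\times M: x\neq y\}$, and we denote by $Q(M)$ the quotient of $P(M)$ by the free involution $(x,y)\mapsto(y,x)$. An action on $M$ induces diagonal actions on both spaces.

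\section{Preliminaries.}\label{s.prel}

\subsection{Embedding theorems.}

We use the standard facts on amalgamated products and HNN extensions \cite[Chapter IV]{ls}. The vertex groups embed, and every element of finite order is conjugate into one of them. The result is finitely presented if the vertex groups are finitely presented and the edge group is finitely generated. It is of type F if the vertex and edge groups are. An extension of groups of type F is of type F, and groups of type F are finitely presented and torsion-free.

Higman's embedding theorem \cite{h2} can be carried out without creating torsion:

\begin{theorem}[see \cite{ch}]\label{t.higman}
Every torsion-free group with a countably generated recursive presentation embeds in a finitely presented torsion-free group.
\end{theorem}

A group $K$ is \textit{mitotic} if for every finitely generated subgroup $L$ there are $s,d\in K$ such that $L$ commutes with $s^{-1}Ls$, and $d^{-1}gd=g\,s^{-1}gs$ for all $g\in L$.

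\begin{theorem}[\cite{bdh}]\label{t.bdh}
\leavevmode
\begin{enumerate}
\item Mitotic groups are acyclic.
\item Every group of type F embeds in an acyclic group of type F.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{os}]\label{t.osin}
Every countable torsion-free group embeds in a torsion-free $2$-generated group with exactly two conjugacy classes.
\end{theorem}

Higman's group $\langle b_i,\ i\in\Z/4 \mid b_{i+1}b_ib_{i+1}^{-1}=b_i^2\rangle$ has no non-trivial finite quotient, and its generators have infinite order \cite{h1}. It is of type F \cite{dv}. The relations show that it is the normal closure of $b_0$.

\begin{lemma}\label{l.plus}
Every non-trivial finitely presented torsion-free group $H$ embeds in a finitely presented torsion-free group $H^+$ which is perfect, has no non-trivial finite quotient, and is the normal closure of $H$. If $H$ is of type F, so is $H^+$.
\end{lemma}

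\begin{proof}
Take non-trivial generators $s_1,\dots,s_k$ of $H$. For each $j$, amalgamate a copy of Higman's group by identifying $b_0$ with $s_j$, and call the result $H^+$. It is generated by these copies, so it is perfect and has no non-trivial finite quotient. Each copy lies in the normal closure of the corresponding $s_j$.
\end{proof}

\subsection{The Borel construction.}

Fix a group and a contractible CW complex $E$ on which it acts freely, permuting the cells. If $H$ is a subgroup and $X$ is an $H$-space, put $X_H=(E\times X)/H$. This is a bundle over $BH=E/H$ with fibre $X$. The pull-back to $X_H$ of a class in $H^*(H)=H^*(BH)$ is denoted by the same letter.

\begin{lemma}\label{l.borel}
Let an acyclic group $K$ act on a space $X$, trivially on $H_*(X)$. Then:
\begin{enumerate}
\item the inclusion of a fibre $X\to X_K$ is a homology equivalence;
\item if $X\neq\emptyset$, the map $H^*(\Delta)\to H^*(X_\Delta)$ is injective for every subgroup $\Delta$ of $K$.
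\end{enumerate}
\end{lemma}

\begin{proof}
In the Serre spectral sequence of $X_K\to BK$ we have $E^2_{p,q}=H_p(K;H_q(X))$. This equals $H_q(X)$ for $p=0$ and vanishes for $p>0$, which gives (1).

For (2), consider the map
$$X_\Delta\to B\Delta\times X_K,\qquad [e,x]\mapsto([e],[e,x]).$$
It is a map of bundles over $B\Delta$, and by (1) it is a homology equivalence on each fibre. Comparing spectral sequences, it is a homology equivalence. The projection $B\Delta\times X_K\to B\Delta$ has a section, so it is injective in cohomology.
\end{proof}

We will also use a standard property of cup products. If a space is the union of open sets $Y_1,\dots,Y_r$, and a class $u$ vanishes on each $Y_j$, then $u^r=0$. Indeed, $u$ lifts to a class relative to $Y_j$ for each $j$, and the product of these lifts is a class relative to the whole space.

\subsection{Duality.}

If $N$ is an $m$-manifold without boundary and $Z\subset N$ is closed, there is an isomorphism
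\begin{equation}\label{e.dual}
H_q(N,N\setminus Z)\cong \bar H_c^{m-q}(Z),
\end{equation}
where $\bar H_c^*$ is Alexander cohomology with compact supports \cite[Section 6.9]{sp}. The orientation of $N$ modulo $2$ is unique, so (\ref{e.dual}) commutes with the homeomorphisms of the pair $(N,Z)$.

\begin{lemma}\label{l.dual}
Let a perfect group $K$ act homologically trivially on a manifold $M$ without boundary. Then $K$ acts trivially on the homology of:
\begin{enumerate}
\item $M\setminus Z$, for every closed set $Z\subset\Fix(K)$;
\item $P(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V'\to V\to V''$ be an exact sequence of $K$-modules with $V'$ and $V''$ trivial. For $k,k'\in K$, the map $k'-1$ sends $V$ into the image of $V'$, so $(k-1)(k'-1)=0$ on $V$. Therefore $k\mapsto k-1$ is a homomorphism from $K$ to the additive group of endomorphisms of $V$. As $K$ is perfect, $V$ is trivial.

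For (1), apply this to
$$H_{q+1}(M,M\setminus Z)\to H_q(M\setminus Z)\to H_q(M).$$
The first module is trivial by (\ref{e.dual}), because $K$ is the identity on $Z$.

For (2), let $n=\dim M$ and apply it to
$$H_{q+1}(M\times M,P(M))\to H_q(P(M))\to H_q(M\times M).$$
The last module is trivial by the K\"unneth formula. Using (\ref{e.dual}) for the diagonal in $M\times M$, and then for $Z=N=M$, the first module is isomorphic to $\bar H_c^{2n-q-1}(M)\cong H_{q+1-n}(M)$. So it is trivial too.
\end{proof}

\section{Proof of Theorem C from Theorem A and Addendum B.}\label{s.C}

Let $G$ be given by Theorem A, and let $G^+$ be given by Lemma \ref{l.plus}. Suppose that $G^+$ acts on a homologically finite manifold $M$. The automorphism group of $H_*(M)$ is finite, so the action is homologically trivial. By Theorem A its kernel contains $G$. Since $G^+$ is the normal closure of $G$, the action is trivial. This proves item (1). The same argument, applied to the groups of Addendum B, proves item (3).

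For item (2), embed $G^+$ in a group given by Theorem \ref{t.osin}. That group is simple, and by item (1) each of its actions on a homologically finite manifold has non-trivial kernel. \qed

\section{Proof of Theorem A, part I: construction of the group $G$.}\label{s.I}

\subsection{Characters of large height.}

For $m\geq1$, let $D_m$ be the group with generators $a_1,\dots,a_m$ and relations
\begin{equation}\label{e.klein}
a_ia_{i+1}a_i^{-1}=a_{i+1}^{-1},\qquad [a_i,a_j]=1\ \text{ for } |i-j|\geq2.
\end{equation}
These are fundamental groups of real Bott manifolds; $D_1=\Z$, and $D_2$ is the Klein bottle group. Let $x_j$ be the character that equals $1$ on $a_j$ and $0$ on the other generators.

For $m\geq 2$ we have $D_m=\langle a_m\rangle\rtimes D_{m-1}$, where $d\in D_{m-1}$ acts on $\langle a_m\rangle\cong\Z$ by the sign $(-1)^{x_{m-1}(d)}$. By induction, $D_m$ is of type F, and each of its elements is uniquely written as $a_m^{k_m}\cdots a_1^{k_1}$.

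\begin{lemma}\label{l.bott}
We have $H^q(D_m)=0$ for $q>m$, and $x_m^m\neq0$ in $H^m(D_m)$.
\end{lemma}

\begin{proof}
This is clear for $m=1$, so let $m\geq2$. The classes $1,x_m$ restrict to a basis of $H^*(\langle a_m\rangle)$. By the Leray--Hirsch theorem, $H^*(D_m)$ is a free $H^*(D_{m-1})$-module with basis $1,x_m$. The first claim follows by induction.

Consider the homomorphism
$$D_m\to\Z\rtimes\Z/2,\qquad a_m^kd\mapsto(k,x_{m-1}(d)).$$
The target is the free product of the groups of order two generated by $(1,1)$ and $(0,1)$. The two characters dual to these generators have zero product, since they come from different summands of a wedge. They pull back to $x_m$ and $x_m+x_{m-1}$. Thus $x_m^2=x_mx_{m-1}$, and $x_m^m=x_mx_{m-1}^{m-1}$, which is non-zero by induction.
\end{proof}

\begin{lemma}\label{l.delta}
There is a $2$-generated, recursively presented, torsion-free group with a character of infinite height.
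\end{lemma}

\begin{proof}
Let $D$ have generators $a_i$, $i\in\Z$, and relations (\ref{e.klein}). It is the direct limit of the groups defined in the same way on finite intervals of indices. Each of these is isomorphic to some $D_m$, and the maps between them are injective by the normal form above. Hence $D$ is torsion-free and contains every $D_m$.

Let $\Delta=D\rtimes\langle t\rangle$, where $t$ has infinite order and $ta_it^{-1}=a_{i+1}$. This group is torsion-free, generated by $a_0$ and $t$, and recursively presented. Define a character $w$ by $w(t)=0$ and $w(a_i)=1$ for all $i$. Its restriction to $D_m$ is $x_1+\dots+x_m$. If $m$ is a power of $2$, then $w^m$ restricts to $x_1^m+\dots+x_m^m$. For $j<m$, the class $x_j$ comes from the quotient $D_j$, so $x_j^m=0$ by Lemma \ref{l.bott}. Therefore $w^m$ restricts to $x_m^m\neq0$.
\end{proof}

\subsection{Blocks.}

\begin{definition}
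A \textit{block} consists of groups $\Delta\subset K\subset A$ and a non-zero character $w$ of $\Delta$, such that:
\begin{itemize}
\item $\Delta$ is finitely generated,
\item $K$ is acyclic, and
\item $A$ is finitely presented, torsion-free and perfect.
\end{itemize}
The \textit{height} of the block is $\hgt(w)$.
\end{definition}

\begin{lemma}\label{l.block}
There is a block of infinite height.
\end{lemma}

\begin{proof}
For a finitely generated torsion-free group $L$, let $\mu(L)$ be the double HNN extension of $L\times L$ with stable letters $s,d$ and relations
$$s^{-1}(g,1)s=(1,g),\qquad d^{-1}(g,1)d=(g,g)\qquad (g\in L).$$
It is finitely generated and torsion-free, and it contains $L=L\times1$.

Let $\Delta$ and $w$ be given by Lemma \ref{l.delta}, and let $K$ be the union of the chain $\Delta\subset\mu(\Delta)\subset\mu(\mu(\Delta))\subset\cdots$. Then $K$ is torsion-free and mitotic, so it is acyclic by Theorem \ref{t.bdh}. A presentation of $\mu(L)$ is obtained effectively from one of $L$, so $K$ has a countably generated recursive presentation. By Theorem \ref{t.higman}, $K$ embeds in a finitely presented torsion-free group $H$. Take $A=H^+$.
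\end{proof}

For a group $A$, we denote by $\tau$ the automorphism $(a,b)\mapsto(b,a)$ of $A\times A$.

\begin{lemma}\label{l.diff}
Let $A$ be finitely generated and perfect. Then there are finitely many elements $g\in A\times A$ such that the corresponding elements $g^{-1}\tau(g)$ generate $A\times A$.
\end{lemma}

\begin{proof}
Let $N$ be the subgroup generated by all the elements $g^{-1}\tau(g)$. Taking $g=(a,1)$, we see that $N$ contains $(a^{-1},a)$ for every $a\in A$. Hence it contains
$$(a^{-1},a)\,(b^{-1},b)\,(ab,(ab)^{-1})=(a^{-1}b^{-1}ab,1).$$
As $A$ is perfect, $N$ contains $A\times1$, and then also $1\times A$. So $N=A\times A$. This group is finitely generated, so finitely many of the elements $g^{-1}\tau(g)$ suffice.
\end{proof}

We denote by $r(A)$ the least number of elements needed in Lemma \ref{l.diff}.

\subsection{A cycle of four blocks.}

Suppose that we are given a block $(\Delta_i,K_i,A_i,w_i)$ for each $i\in\Z/4$. Put $\Lambda_i=A_i\times A_i$, and regard $\Delta_i\subset K_i$ as subgroups of the first factor of $\Lambda_i$.

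\begin{definition}\label{d.G}
The \textit{group of the cycle} is the quotient $G$ of $\Lambda_0*\Lambda_1*\Lambda_2*\Lambda_3$ by the relations
\begin{equation}\label{e.rel}
\delta g\delta^{-1}=\tau^{w_i(\delta)}(g)\qquad\text{for } i\in\Z/4,\ \delta\in\Delta_i,\ g\in\Lambda_{i+1}.
\end{equation}
\end{definition}

\begin{lemma}\label{l.G}
The groups $\Lambda_i$ embed in $G$, and $G$ is infinite, finitely presented and torsion-free. If all the $A_i$ and $\Delta_i$ are of type F, so is $G$.
\end{lemma}

\begin{proof}
It is enough to impose (\ref{e.rel}) on generators of $\Delta_i$ and $\Lambda_{i+1}$, so $G$ is finitely presented. Let $\Delta_i$ act on $\Lambda_{i+1}$ as in (\ref{e.rel}), and put
$$G_i=\Lambda_i*_{\Delta_i}(\Lambda_{i+1}\rtimes\Delta_i).$$
The two factors meet in $\Delta_i$, so $\Lambda_i\cap\Lambda_{i+1}=1$ in $G_i$. Next put
$$G'=G_0*_{\Lambda_1}G_1,\qquad G''=G_2*_{\Lambda_3}G_3.$$
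The subgroups $\Lambda_0\subset G_0$ and $\Lambda_2\subset G_1$ meet $\Lambda_1$ trivially. By the normal form theorem, they generate their free product in $G'$. In the same way $\Lambda_2$ and $\Lambda_0$ generate their free product in $G''$. Comparing presentations,
$$G=G'*_{\Lambda_0*\Lambda_2}G''.$$
The remaining claims follow from the facts recalled in Section \ref{s.prel}.
\end{proof}

\section{Proof of Theorem A, part II: triviality of the actions.}\label{s.II}

\subsection{It suffices to prove Proposition \ref{p.main}.}

\begin{proposition}\label{p.main}
Let $G$ be the group of a cycle of four blocks, and let $n\geq1$. Suppose that
$$\hgt(w_i)\geq 2n+1\ \text{ for all } i,\qquad\text{and}\qquad \hgt(w_0)\geq (2n+1)\,r(A_1).$$
Then every homologically trivial action of $G$ on a manifold of dimension at most $n$ is trivial.
\end{proposition}

Take four copies of the block given by Lemma \ref{l.block}. The hypotheses then hold for every $n$, and Theorem A follows from Lemma \ref{l.G} and Proposition \ref{p.main}.

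For the rest of this section we fix $G$ and $n$ as in the proposition, and a homologically trivial action of $G$ on a manifold $M$ of dimension at most $n$. The interior of $M$ is invariant and dense, and its inclusion in $M$ is a homotopy equivalence. So we may assume that $M$ has no boundary. All Borel constructions are formed with one contractible free $G$-complex $E$.

\subsection{Strategy and outline of the proof.}

For $g\in\Lambda_{i+1}$ and $x\in M$, consider the pair $\{gx,\tau(g)x\}$. If $x$ is held fixed by $\Delta_i$, then $\Delta_i$ preserves this pair and exchanges its two points according to $w_i$. The Main Lemma says that this is impossible unless the two points coincide. It follows that $x$ is fixed by the next group $\Lambda_{i+1}$. Going around the cycle, we find that the four groups $\Lambda_i$ have the same fixed set, which plays the role of the wall.

We then look at the complement of the wall. By the Main Lemma, it is covered by $r(A_1)$ open sets on each of which $w_0^{2n+1}$ vanishes. On the other hand, the acyclic group $K_0$ fixes the wall pointwise, and this forces every non-zero power of $w_0$ to survive on the complement, unless the complement is empty.

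\subsection{The anchors and the Main Lemma.}

\begin{definition}
The points of $\Fix(\Delta_i)$ are the \textit{anchors} of the $i$-th block. For $g\in\Lambda_{i+1}$, we put
$$V(g)=\{x\in M\,:\, gx\neq\tau(g)x\}.$$
\end{definition}

The set $V(g)$ is open, and its complement is the fixed set of $g^{-1}\tau(g)$. Write $g_j=\tau^j(g)$ for $j\in\Z/2$. By (\ref{e.rel}),
\begin{equation}\label{e.swap}
g_j\,\delta=\delta\, g_{j+w_i(\delta)}\qquad\text{for all }\delta\in\Delta_i.
\end{equation}
In particular, $V(g)$ is $\Delta_i$-invariant.

\begin{lemma}[Main Lemma]\label{l.main}
For every $i\in\Z/4$ and $g\in\Lambda_{i+1}$, the class $w_i^{2n+1}$ vanishes in $H^*(V(g)_{\Delta_i})$.
\end{lemma}

\subsection{The Main Lemma implies Proposition \ref{p.main}.}

\textbf{An anchor of one block is an anchor of the next.} Let $x\in\Fix(\Delta_i)$ and $g\in\Lambda_{i+1}$. If $x$ belonged to $V(g)$, then $[e]\mapsto[e,x]$ would be a section of $V(g)_{\Delta_i}\to B\Delta_i$. By the Main Lemma we would get $w_i^{2n+1}=0$ in $H^*(\Delta_i)$, against the hypothesis. So $x$ is fixed by $g^{-1}\tau(g)$ for every $g\in\Lambda_{i+1}$. By Lemma \ref{l.diff},
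$$\Fix(\Delta_i)\subset\Fix(\Lambda_{i+1})\subset\Fix(\Delta_{i+1}).$$

\textbf{The wall.} These inclusions hold for all $i\in\Z/4$, so they are all equalities. Since the $\Lambda_i$ generate $G$, the closed set $Z=\Fix(\Lambda_1)$ is equal to $\Fix(G)$. Put $U=M\setminus Z$. We must show that $U$ is empty.

\textbf{A power of $w_0$ vanishes off the wall.} Let $r=r(A_1)$, and choose $h_1,\dots,h_r\in\Lambda_1$ such that the elements $h_k^{-1}\tau(h_k)$ generate $\Lambda_1$. Then
$$U=V(h_1)\cup\dots\cup V(h_r).$$
Hence $U_{\Delta_0}$ is the union of the open sets $V(h_k)_{\Delta_0}$, and by the Main Lemma $w_0^{2n+1}$ vanishes on each of them. Therefore
\begin{equation}\label{e.vanish}
w_0^{(2n+1)r}=0\quad\text{in } H^*(U_{\Delta_0}).
\end{equation}

\textbf{The wall is the whole manifold.} The group $K_0$ is perfect and fixes $Z$ pointwise. By item (1) of Lemma \ref{l.dual}, it acts trivially on $H_*(U)$. Suppose that $U\neq\emptyset$. As $K_0$ is acyclic, item (2) of Lemma \ref{l.borel} shows that $H^*(\Delta_0)\to H^*(U_{\Delta_0})$ is injective. By (\ref{e.vanish}) we get $\hgt(w_0)<(2n+1)r$, against the hypothesis. Thus $M=\Fix(G)$. \qed

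\subsection{Proof of Main Lemma.}

The following lemma provides a bound that depends only on the dimension.

\begin{lemma}[Uniformity Lemma]\label{l.unif}
If $K$ is an acyclic subgroup of $G$, then $H^q(Q(M)_K)=0$ for all $q>2n$.
\end{lemma}

\begin{proof}
Write $P=P(M)$ and $Q=Q(M)$. The involution $(x,y)\mapsto(y,x)$ commutes with $K$, and $P_K\to Q_K$ is a double covering. By item (2) of Lemma \ref{l.dual}, $K$ acts trivially on $H_*(P)$. By item (1) of Lemma \ref{l.borel}, the inclusion of a fibre $P\to P_K$ is a homology equivalence. It commutes with the deck involutions, so it induces an isomorphism between the spectral sequences
$$H_p(\Z/2;H_q(P))\Rightarrow H_{p+q}(Q),\qquad H_p(\Z/2;H_q(P_K))\Rightarrow H_{p+q}(Q_K).$$
Hence $Q\to Q_K$ is a homology equivalence. Finally, $Q$ is a manifold of dimension at most $2n$, so its cohomology vanishes above degree $2n$.
\end{proof}

\begin{proof}[Proof of Main Lemma \ref{l.main}]
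Write $\Delta=\Delta_i$, $K=K_i$, $w=w_i$ and $V=V(g)$. The class $w\in H^1(V_\Delta)$ is the class of the double covering
$$\widetilde V=(E\times V\times\Z/2)/\Delta\longrightarrow V_\Delta,$$
where $\delta\cdot(e,x,j)=(\delta e,\delta x,j+w(\delta))$. Define
$$\Psi:E\times V\times\Z/2\to E\times P(M),\qquad \Psi(e,x,j)=\big(e,(g_jx,\,g_{j+1}x)\big).$$
The two points are distinct because $x\in V$. By (\ref{e.swap}) we have $g_{j+w(\delta)}\delta x=\delta g_jx$, so $\Psi$ is $\Delta$-equivariant. As $\Delta\subset K$, it induces a map $\widetilde V\to P(M)_K$. Replacing $j$ by $j+1$ exchanges the two points, so this map commutes with the deck involutions. It therefore covers a map
$$\Phi:V_\Delta\to Q(M)_K,$$
and it identifies $\widetilde V$ with the pull-back of $P(M)_K$ by $\Phi$.

Thus $w=\Phi^*c$, where $c\in H^1(Q(M)_K)$ is the class of the covering $P(M)_K\to Q(M)_K$. By Lemma \ref{l.unif} we have $c^{2n+1}=0$, and so $w^{2n+1}=0$ in $H^*(V_\Delta)$.
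\end{proof}

This completes the proofs of Proposition \ref{p.main} and Theorem A.

\section{Proof of Addendum B.}\label{s.B}

For each $m\geq1$, item (2) of Theorem \ref{t.bdh} gives an acyclic group $C_m$ of type F containing $D_m$. Taking $\Delta=D_m$, $K=A=C_m$ and $w=x_m$, we obtain a block $\mathcal B_m$. By Lemma \ref{l.bott}, its height is $m$.

Fix $n\geq 1$. Take $\mathcal B_{2n+1}$ as the $i$-th block for $i=1,2,3$. This determines the number $r=r(A_1)\geq 1$. Then take $\mathcal B_{(2n+1)r}$ as the block with index $0$. By Lemma \ref{l.G}, the group of this cycle is infinite and of type F. It satisfies the hypotheses of Proposition \ref{p.main}, so all its homologically trivial actions on manifolds of dimension at most $n$ are trivial. \qed

\end{document}
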